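\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ent}{\mathsf H}
\newcommand{\Zer}{\mathcal Z}
\newcommand{\defini}{\textbf}
\title{On almost-prime percolation, the Ulam spiral, and moats in polynomial \textsc{gcd} profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Label each point of $\Z^2$ by the \textsc{gcd} of the values that finitely many integer polynomials take there. We prove that one can walk to infinity with bounded steps, on labels having boundedly many prime factors, if and only if some lattice line contains no common complex zero of the polynomials. The prime values of a polynomial in two variables carry such a walk only if the polynomial is constant along a line. This extends the Gaussian moat theorem to all polynomials in two variables, including those for which no periodic moat exists. The proof allows slowly growing steps, and it also applies to the Ulam spiral. It uses the recent zero-free half-plane for Dedekind zeta functions.
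\end{abstract}

Take a polynomial in two variables, and put a stepping stone at each lattice point where its value is prime. Can one reach infinity with steps of bounded length? For $x_1^2+x_2^2$, this is essentially the Gaussian moat problem, and the answer is no \cite{moat}. If the stones are put on the coprime points instead, the answer is yes, and the resulting percolation is studied in \cite{vardi99,martineau,llm}.

Both problems concern a labelling of $\Z^2$ by the \textsc{gcd} of some polynomials. We decide which behaviour occurs for every labelling of this kind.

\section{Introduction}

A \defini{$D$-walk} is a finite or infinite sequence of distinct points of $\Z^2$ in which consecutive points are at Euclidean distance at most $D$. A subset of $\Z^2$ \defini{percolates} if it contains an infinite $D$-walk for some $D$. We write $\omega(m)$ for the number of distinct primes dividing $m$, with $\omega(0)=\infty$.

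The coprime points percolate, since they contain a whole row. Vardi \cite{vardi99} proved much more.
\begin{equation}\tag{A}
\parbox{10.5cm}{\em For the nearest-neighbour graph, the infinite component of the set of coprime points has a positive asymptotic density.}
\end{equation}
The local limit of this set was identified in \cite{ph,martineau}, and it has a unique infinite cluster \cite{martineau,llm}. For Gaussian primes, the question goes back to Gordon in 1962. After work of Gethner and Stark \cite{gs} and of Vardi \cite{vardi98}, it was settled by OpenAI \cite{moat}.
\begin{equation}\tag{B}\label{B}
\parbox{10.5cm}{\em The Gaussian primes do not percolate.}
\end{equation}
Zhang and Popescu have extended \eqref{B} to other quadratic rings; see \cite[Section 2.2]{oak}. We consider the following two questions.
\begin{equation}\tag{Q1}\label{Q1}
\parbox{10.5cm}{\em For which $F\in\Z[x_1,x_2]$ does the set of points where $|F|$ is prime percolate?}
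\end{equation}
\begin{equation}\tag{Q2}\label{Q2}
\parbox{10.5cm}{\em Given $F_1,\dots,F_r\in\Z[x_1,x_2]$, label each $z\in\Z^2$ by $g(z):=\gcd(F_1(z),\dots,F_r(z))$. When do the labels with boundedly many prime factors percolate?}
\end{equation}
The \textsc{gcd} profile of \cite{martineau} is the case $(F_1,F_2)=(x_1,x_2)$.

Let $\Zer\subset\C^2$ be the set of common zeros of $F_1,\dots,F_r$. A \defini{lattice line} is a set $a+\Z u$ with $a,u\in\Z^2$ and $u$ primitive. Call it \defini{free} if $a+\C u$ does not meet $\Zer$. For a single polynomial, this means that the polynomial is a nonzero constant on the line.

\begin{thm}\label{thm:gcd}
The set $\{z\in\Z^2:\omega(g(z))\le\kappa\}$ percolates for some integer $\kappa$ if and only if there is a free line.
\end{thm}

\begin{thm}\label{thm:prime}
Let $F\in\Z[x_1,x_2]$. The set of points where $|F|$ is prime percolates if and only if there is a lattice line on which $|F|$ is constant and prime.
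\end{thm}

Theorem~\ref{thm:gcd} for $x_1^2+x_2^2$ contains \eqref{B}. It also shows that each of
\[
x_1^2+x_2^4,\qquad x_1^3+2x_2^3,\qquad 4x_1^3+27x_2^2,\qquad x_1^2+x_1+x_2
\]
has unboundedly many prime factors along every infinite walk with bounded steps.

The proof of \eqref{B} produces a periodic moat: for each $D$, the multiples of finitely many primes block all infinite $D$-walks. In general there is no such moat. Take $F=x_1^2+x_1+x_2$. The map $t\mapsto t^2+t$ is not onto modulo any prime, so for every finite set of primes there is a whole row on which none of them divides $F$. The prime tuples conjecture even predicts arbitrarily long horizontal runs of prime values, like Euler's run on the row $x_2=41$. Our proof therefore takes into account how far from the origin the walk is. It does so through the following theorem, from the recent preprints of Cureton and Thorner \cite{ct} and of Liu \cite{liu}, which build on \cite{qrh}.
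\begin{equation}\tag{C}\label{C}
\parbox{10.5cm}{\em There is an absolute constant $\theta\in[1/2,1)$ such that no Dedekind zeta function vanishes in the half-plane $\operatorname{Re}s>\theta$.}
\end{equation}

The entropy framework of our proof comes from \cite{moat}. From there we take the degree argument that counts the differences of a walk, and the sampling of an endpoint of a random difference to halve an entropy deficit. We also follow \cite{moat} in testing residues with words of steps, so that the primes near $T$ cost information of order $1/\log T$ per step. That accounting is related to Tao's entropy decrement argument \cite{tao}. We reprove everything we use from \cite{moat}. There are two main new ingredients. Proposition~\ref{prop:wide} excludes the nearly straight walks that finite sieves cannot stop. Lemma~\ref{lem:suspects} uses the birthday paradox to show that the remaining walks can avoid only very few translates of a curve modulo $p$.

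Section~\ref{sec:main} proves both theorems in a quantitative form. Section~\ref{sec:ulam} treats the Ulam spiral.

\section{Answers to \eqref{Q1} and \eqref{Q2}}\label{sec:main}

Fix $F_1,\dots,F_r$, which we may assume are not all zero, and an integer $\kappa\ge0$. Constants may depend on these data. Call $z$ \defini{white} if $\omega(g(z))\le\kappa$ and $z$ lies on no free line. Both theorems follow from the next one.

\begin{thm}\label{thm:quant}
There is $c>0$ such that the following holds for every $\delta>0$ and all large enough $X$. Every $(\log\log X)^c$-walk made of white points of norm at most $X$ has fewer than $\exp((\log X)^\delta)$ points.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:gcd} and \ref{thm:prime}]
The first $\ell$ points of an infinite $D$-walk have norm $O(\ell)$. By Theorem~\ref{thm:quant}, the white points therefore do not percolate. This gives the ``only if'' part of Theorem~\ref{thm:gcd}. It also gives that of Theorem~\ref{thm:prime}: some point where $|F|$ is prime must lie on a free line, and $F$ is constant on that line.

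Conversely, if $a+\Z u$ is free, some $\Z[t]$-linear combination of the $F_i(a+tu)$ is a nonzero integer, and all labels on the line divide it. The converse in Theorem~\ref{thm:prime} is immediate.
\end{proof}

A \defini{run} is a block of consecutive points of a walk. The \defini{width} of a finite subset of $\Z^2$ is the least value of $\max\xi-\min\xi$ on this set, over nonzero linear forms $\xi:\Z^2\to\Z$. We prove that white walks are wide, and that long wide walks are not white.

\begin{prop}\label{prop:wide}
There is $C$ such that the following holds for large $X$ and $2\le D\le\log X$. Consider a $D$-walk of $\ell$ white points of norm at most $X$, and let $w$ be its width.
\begin{enumerate}
\item[(i)] If $\Zer$ contains no complex line of rational direction, then
\[
\log\ell\le D^C\log(w+2)\log\log X.
\]
\item[(ii)] Otherwise, $\log\ell\le e^{CD^2}\log\log X$.
\end{enumerate}
\end{prop}

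Integer vectors will be reduced modulo $p$ without mention. A \defini{curve sieve} consists of a set $\mathcal P$ of primes and, for each $p\in\mathcal P$, a subset $\Omega_p$ and a subgroup $\Gamma_p$ of $\F_p^2$, such that for some integer $C_0\ge1$:
\begin{enumerate}
\item[(S1)] the set $P_T:=\mathcal P\cap(T,2T]$ has at least $T/(C_0\log T)$ elements for large $T$;
\item[(S2)] $p/2\le|\Omega_p|\le2p$, $\Omega_p+\Gamma_p=\Omega_p$, and $|\Omega_p\cap(\Omega_p+v)|\le C_0$ for $v\notin\Gamma_p$;
\item[(S3)] for nonzero $v\in\Z^2$, the product of the $p\in\mathcal P$ with $v\in\Gamma_p$ is at most $(2|v|)^{C_0}$.
\end{enumerate}

\begin{prop}\label{prop:sieve}
Given a curve sieve and $\kappa$, there is $c_0>0$ such that the following holds for large $T_*$. Let $\Lambda:=\lceil\log T_*\rceil$ and $2\le D\le\Lambda^{c_0}$. Consider a $D$-walk with at least $e^{T_*}$ points. Assume that whenever a run has $\ell$ points and width $w$,
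\begin{equation}\label{eq:wide}
\log\ell\le\Lambda^2\log(w+2).
\end{equation}
Then some point of the walk lies in $\Omega_p$ for more than $\kappa$ primes $p\in\mathcal P$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
If $\Zer$ is finite, every point with a nonzero label lies on a free line, so there are no white points. If $\Zer$ contains a line of rational direction, use Proposition~\ref{prop:wide}(ii) with $c\le1/3$.

Otherwise, $\Zer$ contains an irreducible curve $\{G=0\}$ that is not a line of rational direction. We may take $G$ absolutely irreducible, with coefficients in the ring of integers of a number field $K$. It divides every $F_i$ in $K[x_1,x_2]$. Let $\mathcal P$ consist of the sufficiently large primes that split completely in $K$. Chebotarev's theorem gives (S1). For $p\in\mathcal P$, choose a prime $\mathfrak p$ above $p$, and let $\Omega_p\subset\F_p^2$ be the zero set of $G$ modulo $\mathfrak p$. Then $z\in\Omega_p$ implies $p\mid g(z)$. For large $p$, the reduction of $G$ is absolutely irreducible and has the same degree, so $|\Omega_p|=p+O(\sqrt p)$ by \cite{lw}.

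If $\deg G\ge2$, set $\Gamma_p:=\{0\}$, so that (S3) is clear. The reduced curve is not invariant under any nonzero $v\in\F_p^2$, as it would then contain $p$ collinear points. B\'ezout's theorem gives (S2).

If $G=\alpha_1x_1+\alpha_2x_2+\alpha_3$, let $\Gamma_p$ be the direction of the line $\Omega_p$, so that (S2) is clear. For nonzero $v\in\Z^2$, the number $\alpha_1v_1+\alpha_2v_2$ is nonzero, and each $p$ with $v\in\Gamma_p$ divides its norm. This gives (S3).

Now take $T_*:=(\log X)^\delta$ and $D:=(\log\log X)^c$. If $c$ is small and $X$ is large, then $D\le\Lambda^{c_0}$ and $D^C\log\log X\le\Lambda^2$. By Proposition~\ref{prop:wide}(i), every run of our walk satisfies \eqref{eq:wide}. By Proposition~\ref{prop:sieve}, the walk has fewer than $e^{T_*}$ points.
\end{proof}

Section~\ref{sub:wide} proves Proposition~\ref{prop:wide}. Sections~\ref{sub:mix} and \ref{sub:info} prove Proposition~\ref{prop:sieve}.

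\subsection{White walks are wide}\label{sub:wide}

We begin with a sieve on one line. Minimal polynomials are taken primitive in $\Z[t]$, with positive leading coefficient.

\begin{lem}\label{lem:line}
For every $d\ge1$, there is $C_1\ge1$ such that the following holds for large $X$, for $0<\eta\le1/2$ and for $1\le k\le2\log X$. Let $f_1,\dots,f_k$ be distinct minimal polynomials, of degree at most $d$ and with coefficients at most $X^d$ in absolute value. Let $I$ be an interval of integers with
\[
\log|I|\ge\eta^{-C_1}k\log\log X.
\]
Then at most $\eta^k|I|$ integers $j\in I$ satisfy $\omega(f_i(j))\le\kappa$ for all $i$.
\end{lem}

\begin{proof}
The field $K$ generated by a root of $f_i$ has bounded degree, and $\log|\operatorname{disc}K|=O(\log X)$. Inserting \eqref{C} into the explicit formula \cite{lo} gives
\[
\sum_{N\mathfrak p\le x}\log N\mathfrak p=x+O\big(x^\theta\log x\,\log(x|\operatorname{disc}K|)\big).
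\]
Put $y:=(\log X)^{4/(1-\theta)}$. For $x\ge y$, the error is $O(x^{(1+\theta)/2})$. By partial summation, the sum of $1/N\mathfrak p$ over the primes of degree one with $y<N\mathfrak p\le y^B$ is $\log B+O(1)$, uniformly in $B\ge1$.

Let $\mathcal Q$ consist of the primes in $(y,y^B]$ that divide no leading coefficient, discriminant or pairwise resultant of the $f_i$. We have discarded $O(\log^3X)$ primes, each larger than $\log^4X$. Modulo $p\in\mathcal Q$, the $f_i$ have disjoint sets of roots, and the roots of $f_i$ correspond to the primes of degree one above $p$ in its field. Let
\[
S(j):=\#\{p\in\mathcal Q:p\mid f_1(j)\cdots f_k(j)\}.
\]
If $j$ is uniform modulo $\prod_{p\in\mathcal Q}p$, then $S$ is a sum of independent indicators, with mean $\mu=k(\log B+O(1))$.

Let $h:=\lceil k\log(2/\eta)\rceil$. Choose $B=\eta^{-O(1)}$ so that $\mu\ge\max(2\kappa k,16e^2h)$. For $|t|\le1$ we have $\E e^{t(S-\mu)}\le e^{t^2\mu}$. Taking $t^2=h/\mu$ and using $x^{2h}\le(2h)!\cosh x$, we get
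\[
\E(S-\mu)^{2h}\le(4eh\mu)^h.
\]
The function $(S-\mu)^{2h}$ expands into at most $y^{2hB}$ terms, each bounded by $1$ and of period at most $y^{2hB}$. Taking $j$ uniform in $I$ thus changes this moment by at most $2y^{4hB}/|I|$, which is at most $1$ if $C_1$ is large. The integers to be counted satisfy $S\le\kappa k\le\mu/2$. By Markov's inequality, their proportion is at most $2(16eh/\mu)^h\le2e^{-h}\le\eta^k$.
\end{proof}

Suppose that $a+\Z u$ contains a white point, with $|a|,|u|\le2X$. The polynomials $F_i(a+tu)$ are then not all zero, and they have a common root. Call the minimal polynomial $f$ of such a root a \defini{line polynomial} for $(a,u)$. By Gauss's lemma, it divides every $F_i(a+tu)$ in $\Z[t]$. Hence it has bounded degree and coefficients of size at most $X^{O(1)}$. Moreover, $f(j)$ divides $g(a+ju)$ for all $j\in\Z$, and $a+\alpha u\in\Zer$ for every root $\alpha$ of $f$.

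\begin{proof}[Proof of Proposition~\ref{prop:wide}]
(i) Let $\xi$ be a primitive form realising the width, and let $u$ generate its kernel. The walk meets at most $w+1\le2X+1$ lattice lines of direction $u$. We may assume $\ell>w+1$. Two points then share a line, so $|u|\le2X$.

Let $b$ be the number of irreducible components of $\Zer$. For each component $\mathcal C$ and each nonzero $v\in\Z^2$, the set $\mathcal C\cap(\mathcal C-v)$ has $O(1)$ points. Indeed, B\'ezout's theorem applies unless $\mathcal C=\mathcal C-v$, in which case $\mathcal C$ would be a line of direction $v$. Call the line $\{\xi=m\}$ \defini{$k$-singular} if $m=\xi(x)-\xi(v')$ for some component $\mathcal C$, some $v,v'\in\Z^2$ of norm at most $bkD$ with $v\ne0$, and some $x\in\mathcal C\cap(\mathcal C-v)$. There are $O(k^4D^4)$ such lines. Put $k_0:=\lceil\log(w+2)\rceil$. The \defini{order} of a line is the largest $k\le k_0$ for which it is not $k$-singular, or $1$ if there is none.

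Consider a line $a+\Z u$ of order $k$, where $a$ belongs to the walk. Consider a run of $bk$ points starting on this line, and let $v_1=0,v_2,\dots,v_{bk}$ be its displacements from its first point. Choose a line polynomial for each $(a+v_i,u)$. At least $k$ of these are distinct. This is clear for $k=1$. For $k\ge2$, suppose that one polynomial occurs $b+1$ times, and let $\alpha$ be one of its roots. Two of the corresponding points $a+v_i+\alpha u$ lie on the same component of $\Zer$. This makes the line $k$-singular, a contradiction.

Let $\gamma:=c_1D^{-4}$ for a small constant $c_1$, and $\eta:=\gamma/(3D(2D+1)^{2b})$. Suppose that $\log\ell\ge\eta^{-C_1}k_0\log\log X$. There are at most $(2D+1)^{2bk}$ patterns $(v_i)$. Apply Lemma~\ref{lem:line} to each, with $I=\Z\cap[-D\ell,D\ell]$. It shows that at most $\gamma^k\ell$ runs of $bk$ points start on our line. A line of order $k<k_0$ is $(k+1)$-singular. Summing over lines, we get
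\[
\ell-bk_0\le\ell\Big(\sum_{k\ge1}O(k^4D^4)\gamma^k+(w+1)\gamma^{k_0}\Big)\le\ell/2
\]
if $c_1$ is small enough. This contradicts the assumed size of $\ell$. Since $\eta=D^{-O(1)}$, (i) follows.

(ii) Suppose that $\Zer$ contains $\{\xi=\alpha\}$, with $\xi$ a primitive integer form. Then $\alpha$ is algebraic. If $f$ is its minimal polynomial, then $f(\xi(z))$ divides $g(z)$ for all $z$. A step of the walk changes $\xi$ by at most some integer $N=O(D)$. By the prime ideal theorem, $f$ has a root modulo $(\kappa+1)N$ primes of size $O(D^2)$. The Chinese Remainder Theorem gives blocks of $N$ consecutive integers on which $\omega(f)>\kappa$, repeating with period $e^{O(D^2)}$. The values of $\xi$ along the walk can neither enter nor cross such a block. So the walk meets only $N'\le e^{O(D^2)}$ lines $\{\xi=m\}$.

Take $k=1$ and $\eta=1/(6DN')$. If $\log\ell\ge\eta^{-C_1}\log\log X$, Lemma~\ref{lem:line} shows that each of these lines contains at most $\ell/(2N')$ points of the walk. This is absurd, and (ii) follows.
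\end{proof}

\subsection{Sampling a wide walk}\label{sub:mix}

Fix a curve sieve and a walk $z_0,z_1,\dots$ as in Proposition~\ref{prop:sieve}. The walk is deterministic, and we will look at it at random times. Set
\[
\varepsilon:=\frac1{400C_0},\qquad\beta:=600C_0^2,\qquad M':=\lceil C_2\log D\rceil,\qquad M:=(8\kappa+1)M',
\]
where $C_2$ will be chosen in terms of $C_0$ only. Take $c_0\le1$ so small that $2^{M+1}\le\sqrt\Lambda$ for large $T_*$. Define $T_0$ by $T_0^{2^{M+1}}=T_*$, and put $T_i:=T_0^{2^i}$.

From now on, $o(1)$ refers to $T_*\to\infty$, uniformly in $D$, in the walk and in all later choices. Since $\log T_0\ge\sqrt\Lambda/2$, we have $\Lambda^{O(\log\Lambda)}=T_0^{o(1)}$. We write $\ent$ for Shannon entropy and $\mathsf I$ for mutual information; see \cite{cover}. A displacement over at most $N\ge1$ steps has entropy at most $2\log(3DN)$.

The first part of the next proof is the degree argument of \cite{moat}.

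\begin{lem}\label{lem:chords}
Let $V$ be the set of differences of two points of a run of width at least $2Q$. For every integer $1\le q\le Q$, each class modulo $q\Z^2$ contains at most $64\pi D^2|V|/q^2$ elements of $V$.
\end{lem}

\begin{proof}
Choose points $x$, $x+a$, $x+b$ of the run that maximise $A:=|\det(a,b)|$. As the width is positive, $A>0$. Let $\gamma_a,\gamma_b:[0,1]\to\mathbb R^2$ follow the linearly interpolated run from $x$ to $x+a$ and to $x+b$. The map $(s,t)\mapsto\gamma_a(s)-\gamma_b(t)$ induces a map from $\mathbb R^2/\Z^2$ to $\mathbb R^2/(\Z a+\Z b)$. It is homotopic to $(s,t)\mapsto sa-tb$, so it has degree $\pm1$ and is onto. Each $\gamma_a(s)-\gamma_b(t)$ is within distance $D$ of $V$. Hence $A\le\pi D^2|V|$.

Let $\mathcal B$ be the convex hull of $V$. By maximality of $A$, it lies in $\{sa+tb:|s|,|t|\le2\}$, so its area is at most $16A$. The width of the run is the first minimum of the polar body $\mathcal B^*$. Mahler's inequality $\lambda_2(\mathcal B)\lambda_1(\mathcal B^*)\le2$ for successive minima \cite[Chapter VIII]{cassels} shows that $\mathcal B$ contains two independent vectors of $q\Z^2$. Being convex and symmetric, $\mathcal B$ then contains a fundamental domain of $q\Z^2$. The translates of this domain by the elements of $V$ in a given class are disjoint and lie in $2\mathcal B$. There are thus at most $64A/q^2$ of them.
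\end{proof}

We now find a random point of the walk that is almost uniform modulo most primes, even given a large amount of side information.

\begin{lem}\label{lem:mix}
Let $1\le s\le\sqrt{T_*}$ be an integer and let $t\le e^{T_*}/2$ be a time. There is a random time $\tau\in[t,t+\exp(sT_0^{o(1)})]$ with the following property. Let $sT_0^\varepsilon\le T\le T_*/2$, and let $Y$ be a finitely valued random variable, coupled with $\tau$ in any way, with $\ent(Y)\le s$. Then
\[
\frac1{|P_T|}\sum_{p\in P_T}d_{\mathrm{TV}}\big((z_\tau\bmod p,Y),(U_p,Y)\big)=o(1),
\]
where $U_p$ is uniform in $\F_p^2$ and independent of $Y$.
\end{lem}

We call the passage from $t$ to $\tau$ an \defini{$s$-mixing}. It does not depend on $T$.

\begin{proof}
Let $J:=\lceil3\log_2\Lambda\rceil$ and $s_j:=s\Lambda^{5(J-j)+1}$ for $0\le j\le J$. Start from $\tau_0:=t$. Given $\tau_{j-1}$, consider the run of $\lceil\exp(s_j\Lambda^4)\rceil$ points starting at that time. Pick a uniform element of its difference set, represent it by a pair of points according to a fixed rule, and choose one of the two points with a fair coin. Let $\tau_j$ be its time, and put $\tau:=\tau_J$. Then $\tau-t\le e^{s_0}$, and $s_0=sT_0^{o(1)}\le|P_T|$.

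For $S\subset P_T$, write $q_S:=\prod_{p\in S}p$. For a random point $Z$, let $\Delta_k(Z\mid Y)$ be the average over all $S$ of size $k$ of
\[
\frac1k\big(2\log q_S-\ent(Z\bmod q_S\mid Y)\big).
\]
Han's inequality \cite[Section 17.6]{cover} says that the average entropy per coordinate of a $k$-element subfamily is nonincreasing in $k$. Thus, for $k\le k'$,
\begin{equation}\label{eq:han}
\Delta_k(Z\mid Y)\le\Delta_{k'}(Z\mid Y)\le\Delta_{k'}(Z)+\ent(Y)/k'.
\end{equation}

Let $Z:=z_{\tau_{j-1}}$, and let $Z+v$ and $Z+v'$ be the two points of step $j$. By \eqref{eq:wide}, the run has width at least $2\exp(s_j\Lambda)$, so Lemma~\ref{lem:chords} applies to $q=q_S$ whenever $|S|=s_j$. Reducing modulo $q$ all variables other than those conditioned on, we get
\begin{align*}
\ent(Z+v)+\ent(Z+v')&\ge\ent(v-v')+\ent(Z\mid v,v')\\
&\ge2\log q-\log(64\pi D^2)+\ent(Z\mid v,v').
\end{align*}
The integer pair $(v,v')$ has entropy $O(s_j\Lambda^4)=O(s_{j-1}/\Lambda)$. Concavity of entropy and \eqref{eq:han} therefore give
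\[
\Delta_{s_j}(z_{\tau_j})\le\tfrac12\Delta_{s_{j-1}}(z_{\tau_{j-1}})+O(\Lambda^{-1}\log\Lambda).
\]
Since $\Delta_{s_0}(z_t)\le2\Lambda$, we obtain $\Delta_{s_J}(z_\tau)=o(1)$. As $s_J=s\Lambda$, \eqref{eq:han} yields $\Delta_1(z_\tau\mid Y)=o(1)$. This is the average relative entropy between the two laws in the statement, so Pinsker's inequality finishes the proof.
\end{proof}

\subsection{Wide walks cannot avoid a curve}\label{sub:info}

Assume for a contradiction that each point of the walk lies in $\Omega_p$ for at most $\kappa$ primes. We define one random time $\tau$, which will serve for all primes. Start at time $0$. For $i=M,M-1,\dots,1$, perform \defini{stage $i$}:
\begin{itemize}
\item add a uniform integer of $[0,2^{m_i})$, where $m_i:=\lceil T_i^{1+\varepsilon}\rceil$, to reach a time $\sigma_i$;
\item perform a $\lfloor T_i^{1-8\varepsilon}\rfloor$-mixing, to reach a time $\sigma_i'$.
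\end{itemize}
Put $\rho:=\sigma_1'$. In the \defini{last stage}, perform a $\Lambda^2$-mixing from $\rho$ to reach $\rho'$, then add a uniform integer of $[0,T_*)$ to reach $\tau$. All moves use fresh randomness. We have $\tau\le\exp(T_*^{2/3})$, and
\begin{equation}\label{eq:times}
\rho-\sigma_i'\le\exp(T_i^{2/3}),\qquad\rho-\sigma_i\le\exp(T_i^{1-7\varepsilon}),\qquad\tau-\rho\le\exp(T_0^{o(1)}).
\end{equation}

The \defini{batches} of stage $i$ are the sets $P_T$, where $T$ is a power of $\beta$ in $[T_i,T_i^{1+\varepsilon}]$. All batches are disjoint. Split the stages into $8\kappa+1$ groups of $M'$ stages. A point is \defini{clean} for a group if it avoids $\Omega_p$ for every $p$ in the batches of that group. Each point of the walk is clean for all but at most $\kappa$ groups. Let $n:=\lfloor T_0^{1/4}\rfloor$. We can thus fix a group for which a uniformly chosen one of $z_\tau,\dots,z_{\tau+n-1}$ is clean with probability at least $7/8$. Only this group is considered from now on.

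Define the \defini{word}
\[
W:=\big(z_{\tau+j}-z_\tau,\ \mathbf 1_{z_{\tau+j}\text{ is clean}}\big)_{0\le j<n}.
\]
Its entropy is at most $n\log(2(2D+1)^2)\le6n\log D$. Let $R_T(z)$ record the residues of $z$ modulo the primes in $P_T$ and in all smaller batches. Let $R_T^-(z)$ record those for the smaller batches only. Put
\[
\iota_T:=\ent(W\mid R_T^-(z_\tau))-\ent(W\mid R_T(z_\tau)).
\]

\begin{lem}\label{lem:cost}
For every batch, $\iota_T\ge c_2n/\log T$, where $c_2>0$ depends only on $C_0$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:sieve}]
The sum of the $\iota_T$ telescopes, so it is at most $\ent(W)\le6n\log D$. The sum of $1/\log T$ over the batches of one stage is at least $\varepsilon/(3\log\beta)$. Lemma~\ref{lem:cost} gives $M'c_2\varepsilon/(3\log\beta)\le6\log D$. This is false if $C_2$ is large enough.
\end{proof}

It remains to prove Lemma~\ref{lem:cost}. The idea is that about $(T\log T)/n$ words, with their relative positions, reveal information of order $T$ about where the walk is. Fix a batch $P=P_T$, of stage $i$. Write $\sigma,\sigma',R,R^-$ for $\sigma_i,\sigma_i',R_T,R_T^-$.

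A \defini{probe} from $\rho$ is obtained as follows. Run the last stage from $\rho$ to get $\tau$. Then draw a new word $\widetilde W=(v_j,e_j)_{j<n}$ from the conditional law of $W$ given $R(z_\tau)$. This conditional law is computed in the whole scheme started at time $0$, so the draw depends on $\tau$ only through $R(z_\tau)$. The points of the probe are the $z_\tau+v_j$, and those with $e_j=1$ are \defini{marked}.

When $\rho$ comes from the whole scheme, $(R(z_\tau),\widetilde W)$ has the law of $(R(z_\tau),W)$. In particular, $\widetilde W$ is the true word at some point congruent to $z_\tau$ modulo every $p\in P$. Hence the $n$ points of a probe are distinct and within distance $nD$ of each other, and \emph{its marked points avoid $\Omega_p$ for all $p\in P$}.

A \defini{spot} is a uniformly chosen point of a probe, together with its mark. For $A\subset\F_p^2$, let $\nu_\rho(A)$ be the probability, given $\rho$, that a spot is marked and lies in $A$. The total mass of $\nu_\rho$ does not depend on $p$, and its mean is at least $7/8$. Call $\sigma$ \defini{good} if, given $\sigma$, this mass is at least $1/2$ with probability at least $1/2$. Two applications of Markov's inequality show that $\Prob(\sigma\text{ is good})\ge1/2$.

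Let $\Omega_p'$ be the set of $x\in\Omega_p$ such that $x+v\notin\Omega_p$ for all $v\in\Z^2$ with $0<|v|\le nD$. This set is $\Gamma_p$-invariant, and a probe has at most one point in any translate of it. Therefore, for $y\in\F_p^2$,
\begin{equation}\label{eq:hit}
\Prob(\text{a probe has a marked point in }\Omega_p+y\mid\rho)\ge n\,\nu_\rho(\Omega_p'+y).
\end{equation}
Given $\sigma$, call $y\in\F_p^2$ a \defini{suspect} if
\[
\E\big[\min\big(p\,\nu_\rho(\Omega_p'+y),\,T^{2\varepsilon}\big)\ \big|\ \sigma\big]<10^{-9}.
\]
The suspects form a union of cosets of $\Gamma_p$. A translate can be a suspect because it is seldom hit, or because its hits are concentrated on rare values of $\rho$. The two conditions in the test below correspond to these two possibilities.

\begin{lem}\label{lem:suspects}
If $\sigma$ is good, then for all but $o(|P|)$ primes $p\in P$, the suspects occupy fewer than $L:=\lfloor T^{19\varepsilon}\rfloor$ cosets of $\Gamma_p$.
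\end{lem}

\begin{proof}
We condition on $\sigma$ throughout. Note that $(2nD+1)^2\le T^{1/3}$. By (S3), only $O(T^{1/3})$ primes of $P$ have $v\in\Gamma_p$ for some $0<|v|\le nD$. Call $p$ \defini{bad} if it is not one of those and has suspects $y_1,\dots,y_L$ in distinct cosets. For a bad prime, set
\[
A_l:=(\Omega_p'+y_l)\setminus\bigcup_{l'\ne l}(\Omega_p+y_{l'}),\qquad A:=\bigcup_lA_l.
\]
The sets $A_l$ are disjoint. By (S2), $|A_l|\ge p/2-C_0T^{1/3}-C_0L\ge p/3$.

Sample $\sigma'$ and $\rho$. Given $\rho$, sample $k:=\lfloor T^{1-10\varepsilon}\rfloor$ independent spots $x_1,\dots,x_k$. The parameters are chosen so that
\begin{equation}\label{eq:sizes}
kL/p\asymp T^{9\varepsilon}\qquad\text{and}\qquad k^2L/p^2\asymp T^{-\varepsilon}.
\end{equation}
For $u\in\F_p^2$, let $\mathcal E_p(u)$ be the event that:
\begin{enumerate}
\item[(a)] for at least $kL/(48p)$ indices $j$, the spot $x_j$ is marked and $x_j+u\in A$;
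\item[(b)] no $A_l$ contains $x_j+u$ for two different indices $j$.
\end{enumerate}
We say that error terms $e_p\ge0$ are \defini{negligible} if their sum over the bad primes is $o(|P|)$.

\emph{A uniform translate often passes the test.} Let $U_p$ be uniform and independent of everything else. The displacement from $z_{\rho'}$ to a spot has entropy $O(\Lambda)$. By Lemma~\ref{lem:mix}, for each $\rho$, the law of a spot modulo $p$ is within total variation distance $1/4$ of uniform for all but $o(|P|)$ primes. Suppose that this holds for $p$, and that $\nu_\rho$ has mass at least $1/2$. As $\sigma$ is good, this has probability at least $1/2$, up to a negligible error.

The measure $\nu'(x):=\min(\nu_\rho(x),p^{-2})$ then has mass at least $1/4$. The variable $\nu'(A-U_p)$ is at most $|A|/p^2$ and has mean at least $|A|/(4p^2)$. With probability at least $1/8$, it is therefore at least $|A|/(8p^2)\ge L/(24p)$. In that case, the count in (a) is binomial with mean at least $kL/(24p)$, which tends to infinity. So (a) holds for $U_p$ with probability at least $1/16$, up to a negligible error.

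By (S2), the probability that (b) fails for $U_p$ is at most
\[
k^2L\Big(\frac{C_0}{p^2}+\frac2p\,\Prob(x_1-x_2\in\Gamma_p)\Big).
\]
The final uniform move gives $\Prob(x_1=x_2)\le(2nD+1)^2/T_*\le1/T$. If $x_1\ne x_2$, then \eqref{eq:times} and (S3) show that $x_1-x_2\in\Gamma_p$ for at most $T_0^{o(1)}$ primes. The average of $\Prob(x_1-x_2\in\Gamma_p)$ over $P$ is thus at most $T^{-1+o(1)}$. By \eqref{eq:sizes}, the failure probability of (b) is negligible.

\emph{The true position behaves in the same way.} Let $Y$ record the $x_j-z_{\sigma'}$ and the marks. These are determined by $z_\rho-z_{\sigma'}$, the $x_j-z_\rho$ and the marks. Since $k\le T_i^{1-9\varepsilon}$, \eqref{eq:times} gives
\[
\ent(Y)\le O(T_i^{2/3})+kT_0^{o(1)}\le\lfloor T_i^{1-8\varepsilon}\rfloor.
\]
The indicator of $\mathcal E_p(u)$ is a fixed function of $(z_{\sigma'}+u\bmod p,Y)$. By Lemma~\ref{lem:mix}, the probabilities of $\mathcal E_p(0)$ and $\mathcal E_p(U_p)$ differ negligibly. Hence
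\begin{equation}\label{eq:pass}
\Prob(\mathcal E_p(0))\ge1/16-e_p,\qquad\text{with }(e_p)\text{ negligible}.
\end{equation}

\emph{Suspects make the true position fail.} Given $\rho$, call $A_l$ heavy if $\nu_\rho(A_l)>T^{2\varepsilon}/p$, and light otherwise. Let $\Theta$ and $\Theta'$ be the total masses of the heavy and light sets. Because the $y_l$ are suspects, $\E\Theta'\le10^{-9}L/p$. Thus $\Theta'>10^{-5}L/p$ has probability at most $10^{-4}$. If both $\Theta$ and $\Theta'$ are at most $10^{-5}L/p$, then Markov's inequality shows that (a) has conditional probability at most $10^{-3}$.

Suppose finally that $\Theta>10^{-5}L/p$. There are $N\le\Theta pT^{-2\varepsilon}$ heavy sets. With probability $1-o(1)$, the number $h$ of marked spots lying in heavy sets is at least $k\Theta/2$. Given which spots these are, the sets containing them are independent and identically distributed. The probability that these sets are all distinct is largest for the uniform law, so it is at most $\exp(-h(h-1)/(2N))$. By \eqref{eq:sizes},
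\[
h^2/N\ge k^2\Theta T^{2\varepsilon}/(4p)\gg T^\varepsilon.
\]
So (b) has conditional probability $o(1)$.

Altogether, $\Prob(\mathcal E_p(0))\le1/100$ for every bad prime. By \eqref{eq:pass}, there are $o(|P|)$ bad primes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Let $m:=\lfloor T/(8C_0^2)\rfloor\le m_i$. Let $\Xi$ record the time at which stage $i$ begins, and the integer quotient by $2^m$ of its uniform move. Given $\Xi$, the time $\sigma$ is uniform in an interval $I_\Xi$ of $2^m$ integers. Put
\[
N_1:=\lceil10^{10}T^{2\varepsilon}\log T\rceil,\qquad N_2:=\lceil2T^{1-2\varepsilon}/n\rceil,
\]
so that $N_1N_2\le10^{11}(T\log T)/n$. From $\sigma$, sample independent copies $\rho_1,\dots,\rho_{N_1}$ of $\rho$. From each $\rho_a$, sample $N_2$ independent probes, with times $\tau_{ab}$ and words $W_{ab}$. Each $\tau_{ab}$ has the law of $\tau$. Set
\[
\mathcal D:=\big(R^-(z_\sigma),(z_{\tau_{ab}}-z_\sigma)_{a,b}\big),\qquad\mathcal W:=(W_{ab})_{a,b}.
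\]
We bound $\mathsf I(\sigma;\mathcal D,\mathcal W\mid\Xi)$ from both sides.

\emph{Upper bound.} The primes of the smaller batches are at most $2T/\beta$. Chebyshev's bound $\prod_{p\le x}p\le4^x$ gives $\ent(R^-(z_\sigma))\le6T/\beta$. Splitting each displacement at $z_{\rho_a}$ and using \eqref{eq:times}, we get
\[
\ent(\mathcal D)\le6T/\beta+O(N_1T^{1-7\varepsilon})+N_1N_2T_0^{o(1)}=6T/\beta+o(T).
\]
The variable $\mathcal D$ determines every $R^-(z_{\tau_{ab}})$, so
\[
\ent(\mathcal W\mid\mathcal D)\le N_1N_2\,\ent(W\mid R^-(z_\tau)).
\]
The triple $(\mathcal D,\sigma,\Xi)$ determines every $\tau_{ab}$. Given it, the words are independent, with the laws used to define probes. So
\[
\ent(\mathcal W\mid\mathcal D,\sigma,\Xi)=N_1N_2\,\ent(W\mid R(z_\tau)).
\]
By the chain rule,
\begin{equation}\label{eq:upper}
\mathsf I(\sigma;\mathcal D,\mathcal W\mid\Xi)\le\mathsf I(\sigma,\Xi;\mathcal D,\mathcal W)\le6T/\beta+o(T)+N_1N_2\,\iota_T.
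\end{equation}

\emph{Lower bound.} Call $t\in I_\Xi$ a \defini{candidate} if $x-z_\sigma+z_t\notin\Omega_p$ for every $p\in P$ and every marked point $x$ of every probe. The set of candidates contains $\sigma$, and it is determined by $(\Xi,\mathcal D,\mathcal W)$.

Fix $\sigma$, a prime $p\in P$, and $y\in\F_p^2$ that is not a suspect. By \eqref{eq:hit}, the probability that some probe from $\rho_a$ has a marked point in $\Omega_p+y$ is at least
\[
\E\big[1-\exp\big(-T^{-2\varepsilon}p\,\nu_\rho(\Omega_p'+y)\big)\ \big|\ \sigma\big]\ge\tfrac12\cdot10^{-9}\,T^{-2\varepsilon}.
\]
The probability that this happens for no $a$ is at most $T^{-5}$. There are $O(T^3)$ pairs $(p,y)$. So, with probability $1-o(1)$, the vector $z_\sigma-z_t$ is a suspect for every candidate $t$ and every $p\in P$.

Suppose that this holds and that $\sigma$ is good. This has probability at least $1/3$. We count the candidates in the spirit of the larger sieve \cite{gallagher}. Let $j:=\lceil2C_0m/\log T\rceil$, which is at most $|P|/2$ by (S1). By Lemma~\ref{lem:suspects}, we can choose $j$ primes of $P$ whose suspects occupy fewer than $L$ cosets. Their product is at least $e^{2C_0m}>(2D2^m)^{C_0}$. By (S3), distinct times in $I_\Xi$ give distinct tuples of cosets for these primes. The number of candidates is therefore at most
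\[
L^j\le\exp(40C_0\varepsilon m)=e^{m/10}.
\]
Since $\ent(\sigma\mid\Xi)=m\log2$, it follows that
\[
\mathsf I(\sigma;\mathcal D,\mathcal W\mid\Xi)\ge\tfrac13\big(\log2-\tfrac1{10}\big)m\ge\frac{T}{48C_0^2}.
\]
As $6/\beta=1/(100C_0^2)$, comparison with \eqref{eq:upper} gives $N_1N_2\,\iota_T\ge T/(100C_0^2)$ for large $T_*$. The lemma follows, with $c_2=10^{-13}C_0^{-2}$.
\end{proof}

\subsection{Remarks}

Statement \eqref{C} is used only in Lemma~\ref{lem:line}, and only for the fields generated by roots of line polynomials. For a homogeneous polynomial $F$, these fields form a finite set, so the classical prime ideal theorem is enough. For polynomials of degree at most $2$, the zero-free half-plane for Dirichlet $L$-functions \cite{qrh} is enough. Proposition~\ref{prop:sieve} does not use \eqref{C}.

Theorem~\ref{thm:quant} also excludes infinite white walks with $|z_{t+1}-z_t|\le(\log\log|z_t|)^c$ for all large $t$: stop such a walk when it first leaves the disc of radius $X$. For Gaussian primes, Vardi's model \cite{vardi98} predicts a threshold at steps of order $\sqrt{\log|z|}$. Our method does not reach this order, since using the primes near $T$ requires a walk of length exponential in $T$.

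\section{A further generalisation: the Ulam spiral}\label{sec:ulam}

Ulam's spiral numbers $\Z^2$ by the positive integers, winding around the origin. The diagonals cut $\Z^2$ into four wedges, each half-diagonal being assigned to one of its two neighbours. On the right, top, left and bottom wedges, the label $\mathsf U(z)$ is respectively
\[
4x_1^2-3x_1+x_2+1,\quad 4x_2^2-x_2-x_1+1,\quad 4x_1^2-x_1-x_2+1,\quad 4x_2^2-3x_2+x_1+1.
\]
The spiral is known for its lines rich in primes. These cannot be assembled into a route to infinity.

\begin{thm}
For every $\kappa$, the set $\{z:\omega(\mathsf U(z))\le\kappa\}$ does not percolate. In particular, the primes of the Ulam spiral do not percolate.
\end{thm}

\begin{proof}
Suppose that the set contains an infinite $D$-walk, with $D\ge2$. For large $X$, take the run of $\ell:=\lfloor X/(8D)\rfloor$ points that starts at the first point of norm at least $X/2$. It lies in the annulus $X/4\le|z|\le X$.

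None of the four polynomials is constant on a line. By Theorem~\ref{thm:quant}, no $\lceil\exp(\sqrt{\log X})\rceil$ consecutive points of the run lie in a single wedge. Each point of the run is thus within distance $O(D\exp(\sqrt{\log X}))$ of a half-diagonal. The half-diagonals are far apart in the annulus, so it is the same one for all points. Hence one of the forms $\xi=x_1\pm x_2$ varies on the run by at most $w=O(D\exp(\sqrt{\log X}))$, and points of the run with the same value of $\xi$ lie in the same wedge.

The proof of Proposition~\ref{prop:wide}(i) now applies with this $\xi$ and this $w$. Take for $\Zer$ the union of the four parabolas, and on each line take a line polynomial for the relevant wedge. That proof uses only two properties of line polynomials besides their size: their roots give points of $\Zer$, and their values divide the labels of the points of the walk. Both hold here. We obtain $\log\ell=O_D(\sqrt{\log X}\log\log X)$, which is false for large $X$.
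\end{proof}

\end{document}
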